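\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}

\title{Fixed-distance codes that beat BCH codes\\ by a constant factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $q$-ary BCH code of length $n$ and fixed minimum distance $d$ has
redundancy about $(1-1/q)\,d\log_q n$. For $q>2$ this is far from the Hamming
bound, which is about $\frac12 d\log_q n$. Yet over each fixed field, better
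codes have been known for only finitely many $d$. We construct explicit,
efficiently decodable linear codes that lower the constant from $3/4$ to $2/3$
over $\F_4$, and from $7/8$ to $6/7$ over $\F_8$. We also improve the constant
for every alphabet whose size is not a prime power. Over four symbols, our
codes are optimal in a natural class of algebraic constructions. They yield
qubit stabilizer codes with about $\frac23d\log_2n$ checks, against
$\frac34d\log_2n$ for quantum BCH codes, and polynomially smaller quaternary
orthogonal arrays. We also obtain new bounds for the problem of Csajb\'ok,
Mukkamala and Nagy on triangle-free sets in exact-distance Hamming graphs.
\end{abstract}

\section{Introduction}

Let $[q]=\{0,\dots,q-1\}$, and let $A_q(n,d)$ be the largest size of a code in
$[q]^n$ with minimum Hamming distance at least $d$. For fixed $q$ and $d$, the
\emph{redundancy coefficient} is
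\[
 c(q,d)=\liminf_{n\to\infty}\frac{n-\log_qA_q(n,d)}{\log_q n}.
\]
Thus codes of size $q^n/n^{e+o(1)}$ show that $c(q,d)\le e$. Throughout the
paper we write
\[
 r=d-1 .
\]
Determining $c(q,d)$ is a classical problem. It also underlies the recent work
of Csajb\'ok, Mukkamala and Nagy~\cite{CMN} on subsets of $[q]^n$ with no three
words at pairwise distance $r$. Several of their lower bounds come from codes,
and they conjecture that for even $r$ the true order is that of the Hamming
bound.

\subsection{Previous results}

The Hamming bound and extended BCH codes give
\begin{equation}\label{eq:bch}
 \Bigl\lfloor\frac r2\Bigr\rfloor\le c(q,r+1)\le
 \Bigl\lfloor\frac{(q-1)r}{q}\Bigr\rfloor ,
\end{equation}
where the upper bound requires $q$ to be a prime power. For other $q$ one
passes to the next prime power, since $c(q,d)$ is nondecreasing in $q$
(Gevorkyan; see \cite[Lemma~2]{YD}). For $q=2$ the two bounds agree.

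For $q>2$, codes better than BCH codes were first found at distances $4$, $5$
and $6$. For example, $c(4,5)=2$ by work of Gevorkyan et al.\ and of Dumer and
Zinoviev~\cite{DZ}; see \cite[Section~II]{YD} for a survey. Dumer~\cite{Dumer}
asked whether the upper bound in \eqref{eq:bch} can be improved for larger $d$.
Yekhanin and Dumer~\cite{YD} proved $c(q,d)\le d-3+1/(d-2)$, and in October
2026 Yekhanin~\cite{Yek} proved $c(q,d)\le d-3$ for $d\ge4$. These bounds
improve \eqref{eq:bch} only when $d\le q+1$, and then by at most $1$. For prime
powers $q$ and $d\ge7$, the state of the art \cite[Section~1.2]{Yek} is
\begin{equation}\label{eq:old}
 c(q,r+1)\le\min\Bigl\{r-2,\ \Bigl\lfloor\frac{(q-1)r}{q}\Bigr\rfloor\Bigr\}.
\end{equation}
To our knowledge, there was no field over which the BCH coefficient had been
beaten for infinitely many distances, even by nonlinear codes.

\subsection{New results}

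Our main theorem beats it by an amount linear in the distance. Put
\[
 e_4(r)=\Bigl\lfloor\frac{2r}{3}\Bigr\rfloor,\qquad
 e_8(r)=\begin{cases}
 \lfloor 6r/7\rfloor-1&\text{if } r\equiv5,6\pmod 7,\\
 \lfloor 6r/7\rfloor&\text{otherwise.}
 \end{cases}
\]

\begin{theorem}\label{thm:main}
Let $q\in\{4,8\}$ and $n>r\ge2$. There is an explicit $\F_q$-linear code of
length $n$, minimum distance at least $r+1$, and redundancy at most
\[
 e_q(r)\,\bigl\lceil\log_q\bigl((q-1)n+1\bigr)\bigr\rceil .
\]
It can be decoded from $\lfloor r/2\rfloor$ errors in polynomial time. In
particular, for all $d\ge3$,
\[
 c(4,d)\le\Bigl\lfloor\frac{2(d-1)}3\Bigr\rfloor,\qquad
 c(8,d)\le\Bigl\lfloor\frac{6(d-1)}7\Bigr\rfloor .
\]
\end{theorem}

For $q=4$ this improves \eqref{eq:old} at $d=8$, at $d=9$, and at every
$d\ge11$:
\[
\begin{array}{l|ccccccc}
 d&8&9&11&13&20&50&101\\\hline
 \text{previous bound on }c(4,d)&5&6&7&9&14&36&75\\
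 \text{Theorem~\ref{thm:main}}&4&5&6&8&12&32&66
\end{array}
\]
As $d$ grows, it closes one third of the gap between BCH codes and the Hamming
bound. For $q=8$ it improves \eqref{eq:old} first at $d=13$, and at all
sufficiently large $d$.

A companion construction removes the prime-power hypothesis from
\eqref{eq:bch}.

\begin{theorem}\label{thm:allq}
Fix integers $q,r\ge2$ and put $e=\lfloor(q-1)r/q\rfloor$. As $n\to\infty$,
\[
 A_q(n,r+1)\ge(1-o(1))\,\frac{q^{n-1}}{(qn)^e}.
\]
\end{theorem}

Together, these theorems lower the best known bound on
$\limsup_{d\to\infty}c(q,d)/d$ for $q=4$, for $q=8$, and for every $q$ that is
not a prime power.

We also show that $\lfloor2r/3\rfloor$ is the exact limit of BCH-type
constructions over three or four symbols. No system of algebraic checks that is
valid for all choices of locators in an algebraically closed field can do
better. The precise statement is Theorem~\ref{thm:barrier}.
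Section~\ref{sec:apps} gives the consequences for orthogonal arrays and quantum
codes, and Section~\ref{sec:exact} returns to the problem of~\cite{CMN}.

\subsection{The idea}

Replace each quaternary symbol by a word of the binary simplex code
$\{000,011,101,110\}$. This doubles every distance. Give the three bits of one
symbol the locators $t,\omega t,\omega^2t$, where $\omega$ is a primitive cube
root of unity. To exclude binary words of weight at most $2r$, it suffices to
make $2r$ consecutive power sums of the locators vanish. As in a binary BCH
code, the even power sums cost nothing. The power sums with index divisible by
three also cost nothing, because the three locators have the same cube and the
three bits have even sum. This leaves $2r\cdot\frac12\cdot\frac23=\frac23r$
checks.

The ingredients are classical. The concatenated structure of cyclic codes was
studied by Berlekamp and Justesen~\cite{BJ} and by Jensen~\cite{Jensen}. It is
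normally used to bound the distance of a binary code by that of its outer code,
and we use it in the opposite direction. Theorem~\ref{thm:allq} combines the
same orbits of locators with the power-sum method of Bose and Chowla~\cite{BC}
and Graham and Sloane~\cite{GS}.

\section{The linear codes}\label{sec:linear}

Let $q=2^k$ with $k\ge2$. Put $m=\lceil\log_q((q-1)n+1)\rceil$ and
$K=\F_{q^m}$. Since $(q^m-1)/(q-1)\ge n$, we can choose $t_1,\dots,t_n\in K^*$
in distinct cosets of $\F_q^*$. Let $\Tr(y)=\sum_{s=0}^{k-1}y^{2^s}$ be the
trace from $\F_q$ to $\F_2$. For $x\in\F_q^n$ and $j\in\mathbb Z$, define
\[
 E(x)=\{at_i:\ 1\le i\le n,\ a\in\F_q^*,\ \Tr(x_i/a)=1\},
 \qquad P_j(x)=\sum_{u\in E(x)}u^j .
\]

\begin{lemma}\label{lem:sums}
The set $E(x)\subseteq K^*$ determines $x$ and has exactly $\frac q2\wt(x)$
elements. For every integer $j$ we have $P_{2j}(x)=P_j(x)^2$ and
\begin{equation}\label{eq:P}
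 P_j(x)=\begin{cases}
 \sum_{i=1}^n x_i^{2^s}t_i^{\,j}
   &\text{if } j\equiv2^s\pmod{q-1}\text{ with }0\le s<k,\\
 0&\text{if there is no such }s.
 \end{cases}
\end{equation}
In particular, $P_0(x)=0$.
\end{lemma}

\begin{proof}
The elements $at_i$ are all distinct. Hence $E(x)$ determines every value
$\Tr(x_i/a)$, and these values determine $x_i$ because the trace form is
nondegenerate. A zero coordinate contributes nothing to $E(x)$. If $x_i\ne0$,
then $x_i/a$ runs over $\F_q^*$, which contains exactly $q/2$ elements of trace
one. This gives the size of $E(x)$. The identity $P_{2j}=P_j^2$ holds because
$K$ has characteristic two. Finally,
\[
 P_j(x)=\sum_{i=1}^n\sum_{a\in\F_q^*}\Tr(x_i/a)\,(at_i)^j
 =\sum_{i=1}^n t_i^{\,j}\sum_{s=0}^{k-1}x_i^{2^s}
   \sum_{a\in\F_q^*}a^{\,j-2^s}.
\]
The innermost sum is $1$ if $q-1$ divides $j-2^s$, and $0$ otherwise. The
residues $1,2,\dots,2^{k-1}$ are distinct and nonzero modulo $q-1$. This proves
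\eqref{eq:P} and the last assertion.
\end{proof}

Let $J_q$ be the set of odd integers, positive or negative, that are congruent
to one of $1,2,\dots,2^{k-1}$ modulo $q-1$.

\begin{proposition}\label{prop:window}
Let $I$ be a set of $qr/2$ consecutive integers containing $0$. Then
\[
 C_I=\{x\in\F_q^n:\ P_j(x)=0\text{ for all }j\in I\cap J_q\}
\]
is an $\F_q$-linear code of redundancy at most $m|I\cap J_q|$ with no nonzero
word of weight at most $r$. It can be decoded from $\lfloor r/2\rfloor$ errors
in polynomial time.
\end{proposition}

\begin{proof}
By \eqref{eq:P}, each $P_j$ with $j\in J_q$ is additive and satisfies
$P_j(\lambda x)=\lambda^{2^s}P_j(x)$ for $\lambda\in\F_q$. Its kernel is
therefore an $\F_q$-subspace of index at most $|K|=q^m$. This proves linearity
and the bound on the redundancy.

Let $x\in C_I$. If $j\in I$ is odd, then $P_j(x)=0$: this holds by definition
if $j\in J_q$, and by \eqref{eq:P} otherwise. Every nonzero $j\in I$ has the
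form $2^vj'$ with $j'$ odd. Since $j'$ lies between $0$ and $j$, it belongs to
$I$, and so $P_j(x)=P_{j'}(x)^{2^v}=0$. Also $P_0(x)=0$. Thus
\begin{equation}\label{eq:all}
 \sum_{u\in E(x)}u^j=0\qquad\text{for every }j\in I .
\end{equation}
Suppose that $1\le\wt(x)\le r$. Then $w=|E(x)|$ satisfies
$1\le w\le qr/2=|I|$. Consider the $w\times w$ matrix $(u^j)$, where
$u\in E(x)$ and $j$ runs over the first $w$ elements of $I$. It is a
Vandermonde matrix on distinct elements, with column $u$ multiplied by
$u^{\min I}\ne0$. It is therefore nonsingular. But \eqref{eq:all} says that its
columns sum to zero, a contradiction.

For decoding, suppose we receive $y=x+z$ with $x\in C_I$ and $\wt(z)\le r/2$.
Then $P_j(z)=P_j(y)$ for all $j\in I$. We thus know $|I|$ consecutive power
sums of the set $E(z)$, which has at most $|I|/2$ elements. The usual BCH
decoder \cite[Chapter~9]{MS} recovers $E(z)$ from these sums, and $E(z)$
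determines $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to choose $I$ with $|I\cap J_q|=e_q(r)$.

The set $J_4$ consists of the integers congruent to $1$ or $5$ modulo $6$, and
we need $|I|=2r$. For $r=2,3,4$, use the following intervals.
\[
\begin{array}{c|ccc}
 r&2&3&4\\\hline
 I&[0,3]&[0,5]&[-4,3]\\
 I\cap J_4&\{1\}&\{1,5\}&\{-1,1\}
\end{array}
\]
To pass from $r$ to $r+3$, extend $I$ to the right by six integers. This adds
two elements of $J_4$, and $e_4(r+3)=e_4(r)+2$.

The set $J_8$ consists of the integers congruent to $1$, $9$ or $11$ modulo
$14$:
\[
 J_8=\{\dots,-13,-5,-3,1,9,11,15,23,25,29,\dots\}.
\]
Now we need $|I|=4r$. For $2\le r\le8$, use the following intervals.
\[
\begin{array}{c|ccccccc}
 r&2&3&4&5&6&7&8\\\hline
 I&[-2,5]&[-2,9]&[-12,3]&[-12,7]&[-2,21]&[-2,25]&[-12,19]\\
 |I\cap J_8|&1&2&3&3&4&6&6
\end{array}
\]
To pass from $r$ to $r+7$, extend $I$ by $28$ integers. This adds six elements
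of $J_8$, and $e_8(r+7)=e_8(r)+6$.
\end{proof}

\begin{example}
Take $q=4$, $r=7$ and $I=[-4,9]$. Let $t_1,\dots,t_n$ represent all
$n=(4^m-1)/3$ cosets of $\F_4^*$ in $\F_{4^m}^*$. The four equations
\[
 \sum_i x_i^2t_i^{-1}=\sum_i x_it_i=\sum_i x_i^2t_i^5=\sum_i x_it_i^7=0
\]
define a linear quaternary code of distance at least $8$ and redundancy at most
$4m$. The extended BCH code of designed distance $8$ uses five equations over
$\F_{4^m}$ and a parity check.
\end{example}

\section{Arbitrary alphabets}\label{sec:allq}

\begin{proof}[Proof of Theorem~\ref{thm:allq}]
By the prime number theorem for arithmetic progressions, there is a prime
$p\equiv1\pmod q$ with $p>\max\{qn,r\}$ and $p=(1+o(1))qn$. Let
$\zeta\in\F_p^*$ have order $q$. Choose $t_1,\dots,t_n\in\F_p^*$ in distinct
cosets of $\langle\zeta\rangle$. Color $x\in[q]^n$ by the values
\[
 \sum_i x_i \bmod q
 \qquad\text{and}\qquad
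 \sum_i(\zeta^{x_i}t_i)^j\in\F_p\quad(1\le j\le r-1,\ q\nmid j).
\]
There are $r-1-\lfloor(r-1)/q\rfloor=e$ such indices $j$, and hence at most
$qp^e$ colors. It suffices to show that every color class has minimum distance
greater than $r$.

Suppose that $x$ and $y$ have the same color and differ exactly on a set $D$ of
$w$ coordinates, where $1\le w\le r$. The sets
\[
 X=\{\zeta^{x_i}t_i:i\in D\},\qquad Y=\{\zeta^{y_i}t_i:i\in D\}
\]
are disjoint and have $w$ elements each. Their $j$th power sums agree for all
$1\le j\le r-1$. If $q\nmid j$, this follows from the coloring. If $q\mid j$,
both sums equal $\sum_{i\in D}t_i^j$. Since $p>r$, Newton's identities show that
the first $w-1$ elementary symmetric functions of $X$ and $Y$ agree. Their
products also agree, since
$\sum_{i\in D}x_i\equiv\sum_{i\in D}y_i\pmod q$. Hence
$\prod_{u\in X}(T-u)=\prod_{u\in Y}(T-u)$ in $\F_p[T]$. This gives $X=Y$, a
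contradiction.
\end{proof}

\begin{remark}
Both constructions encode the alphabet by $q$ binary words, and in both the
coefficient of $r$ is half the average distance between distinct words. The unit
vectors of this section give $1-1/q$ once one redundant coordinate is deleted.
Section~\ref{sec:linear} gives $kq/(4(q-1))$, which is the value for the cube
$\{0,1\}^k$. The minimum total distance among $q$ distinct binary words is
$(q-1)^2$, except for $q=4$ and $q=8$, where the cube does better~\cite{JKM}.
This indicates why these two alphabets are special for our method.
\end{remark}

\section{Optimality among algebraic checks}

We now make precise what we mean by a BCH-type construction. We allow any
characteristic, additive or multiplicative checks, and arbitrary dependence on
the symbols. We also allow the symbol counts to be checked free of charge.

\begin{definition}
An \emph{algebraic check system of dimension $e$} for the alphabet $[q]$
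consists of
\begin{itemize}
\item an algebraically closed field $F$, a cofinite set $U\subseteq F^*$, and a
finite subgroup $\Gamma\le F^*$;
\item a commutative algebraic group $G$ of dimension $e$ over $F$, and a morphism
$\gamma_a:U\to G$ for each $a\in[q]$.
\end{itemize}
Given locators $t_1,\dots,t_n\in U$ in distinct cosets of $\Gamma$, the
\emph{syndrome} of $x\in[q]^n$ is $\sum_i\gamma_{x_i}(t_i)$. The system
\emph{detects $r$ errors} if the following holds for every $n$ and every such
choice of locators: distinct words that are at distance at most $r$ and contain
each symbol equally often have different syndromes.
\end{definition}

For example, if $G=F^e$, the checks are $e$ sums of rational functions of the
locators. BCH codes have this form, with $\Gamma$ trivial. So do the codes of
Sections~\ref{sec:linear} and~\ref{sec:allq}, with $\Gamma=\F_q^*$ and
$\Gamma=\langle\zeta\rangle$, since their distance proofs hold unchanged over
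the algebraic closure. The codes of~\cite{Yek} do not, because they restrict
the locators to a Behrend-type set.

\begin{theorem}\label{thm:barrier}
Let $q\ge3$ and $r\ge2$. Every algebraic check system for $[q]$ that detects
$r$ errors has dimension at least $\lfloor2r/3\rfloor$. For $q=3$ and $q=4$
this bound is attained for every $r$.
\end{theorem}

\begin{proof}
The quaternary construction attains the bound, and so does its restriction to
three symbols.

For the lower bound, form $\lfloor r/3\rfloor$ blocks of three indices, and one
further block of two indices if $r\equiv2\pmod3$. Let $w\le r$ be the number of
indices and $b$ the number of blocks. In all three residue classes,
$w-b=\lfloor2r/3\rfloor$. Define $x,y\in[q]^w$ by putting $x=(0,1,2)$ and
$y=(1,2,0)$ on each block of size three, and $x=(0,1)$ and $y=(1,0)$ on the
block of size two. Consider the morphism
\[
 \Phi:U^w\to G,\qquad
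 \Phi(t)=\sum_{i=1}^w\bigl(\gamma_{x_i}(t_i)-\gamma_{y_i}(t_i)\bigr).
\]
It vanishes on the $b$-dimensional set $\Delta$ of tuples that are constant on
each block.

Choose $t^0\in\Delta$ whose $b$ values lie in distinct cosets of $\Gamma$. Let
$W$ be the set of $t\in U^w$ such that $t_i\ne gt_j$ whenever
$t^0_i\ne gt^0_j$, for all $i,j$ and all $g\in\Gamma$. This is an open subset
of $U^w$ containing $t^0$. Two coordinates of a point of $W$ lie in the same
coset of $\Gamma$ only if they belong to the same block and are equal.

Suppose that $e<w-b$. The fiber $W\cap\Phi^{-1}(0)$ is nonempty, so by the
theorem on the dimension of fibers \cite[Exercise~II.3.22]{Har} it has dimension
at least $w-e>b$. It therefore contains a point $t\notin\Delta$.

Discard each block on which $t$ is constant; such a block contributes zero to
$\Phi(t)$. At least one block remains. Next consider a block of size three in
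which exactly two coordinates have a common value $u$. Any two arcs of the
cycle $0\to1\to2\to0$ are consecutive, so the two corresponding terms have the
form
\[
 \bigl(\gamma_a(u)-\gamma_{a'}(u)\bigr)+
 \bigl(\gamma_{a'}(u)-\gamma_{a''}(u)\bigr)
 =\gamma_a(u)-\gamma_{a''}(u),\qquad a\ne a''.
\]
Replace these two indices by one index with locator $u$, at which the two words
have the symbols $a$ and $a''$.

We are left with between $2$ and $r$ locators, in distinct cosets of $\Gamma$,
and two words that differ at all of them. These words have the same symbol
counts and the same syndrome. So the system does not detect $r$ errors.
\end{proof}

\section{Orthogonal arrays and quantum codes}\label{sec:apps}

Duals of BCH codes give $r$-wise independent uniform variables in $\F_4$ on a
sample space of size $O_r(n^{\lfloor3r/4\rfloor})$. Equivalently, they give
orthogonal arrays of strength $r$ with that many rows. For $n=4^m-1$ large,
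Hermitian quantum BCH codes on $n$ qubits with distance at least $r+1$ have
$\lceil3r/4\rceil\log_2(n+1)$ stabilizer generators~\cite{AKS}. In both settings
we replace $3/4$ by $2/3$.

\begin{corollary}
Fix $r\ge2$ and put $e=\lfloor2r/3\rfloor$.
\begin{enumerate}
\item For every $n>r$ there are $n$ variables that are uniform on $\F_4$ and
$r$-wise independent, defined on an explicit uniform sample space of size at
most $(12n)^e$.
\item For every large $n$ there is an explicit qubit stabilizer code
$[[n',k',\ge r+1]]$ with
\[
 n-O_r(\log^2n)\le n'\le n,\qquad n'-k'\le e\log_2(12n).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Let $m=\lceil\log_4(3n+1)\rceil$, so that $4^m\le12n$. By
Theorem~\ref{thm:main} there is an $R\times n$ matrix $H$ over $\F_4$, with
$R\le em$, in which any $r$ columns are linearly independent. If $v$ is uniform
in $\F_4^R$, then any $r$ coordinates of $vH$ are independent and uniform. This
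proves the first part.

For the second part we use the puncturing idea of Rains~\cite{Rains}. Let
$h_1,\dots,h_n$ be the columns of $H$, and let $\dagger$ denote conjugate
transpose. The matrices $h_ih_i^\dagger$ lie in the space of Hermitian
$R\times R$ matrices, which has dimension $R^2$ over $\F_2$. Their total sum is
therefore the sum of at most $R^2$ of them. Delete the corresponding columns.
The remaining matrix $H'$ has $n'\ge n-R^2$ columns and satisfies
$H'H'^\dagger=0$.

The row space $D$ of $H'$ is thus Hermitian self-orthogonal. Its Hermitian dual
is the conjugate of $\ker H'$, which has distance at least $r+1$. A Hermitian
self-orthogonal code $D\le\F_4^{n'}$ with dual distance at least $r+1$ yields an
$[[n',n'-2\dim D,\ge r+1]]$ stabilizer code~\cite{CRSS}. Finally,
$2\dim D\le2em\le e\log_2(12n)$.
\end{proof}

\section{Exact-distance Hamming graphs}\label{sec:exact}

Let $H_q(n,r)$ be the graph on $[q]^n$ that joins words at distance exactly
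$r$. Let $\alpha_s(H_q(n,r))$ be the largest size of a vertex set inducing no
$K_s$, and put $T_q(n,r)=\alpha_3(H_q(n,r))$. Building on the binary theorem of
Balogh, Chen and Li~\cite{BCL}, Csajb\'ok, Mukkamala and Nagy~\cite{CMN} proved
that
\begin{equation}\label{eq:even}
 \alpha_s(H_q(n,2h))=O_{h,s}(q^n/n^h).
\end{equation}
They conjectured that this is sharp for $s=3$. Their two general lower bounds
on $T_4(n,r)$ both have the form $4^n/n^{3r/4+O(1)}$. At distance three they
proved a constant upper bound on the density $T_q(n,3)/q^n$, and asked whether
it can be replaced by one that tends to zero.

\begin{theorem}\label{thm:exact}
\leavevmode
\begin{enumerate}
\item For $n>r\ge2$, we have $T_4(n,r)\ge4^n/(12n)^{\lfloor2r/3\rfloor}$.
\item If $q\ge3$, $h\ge1$ and $(q,h)\ne(3,1)$, then
$T_q(n,2h+1)\le3hq\cdot q^n/n$. In particular, $T_q(n,3)=q^nn^{-1+o(1)}$ for
every fixed $q\ge4$.
\item For all $q\ge2$ and $h\ge1$ there is an $s_0$ such that
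$\alpha_s(H_q(n,2h))=\Theta_{q,h,s}(q^n/n^h)$ for every fixed $s\ge s_0$.
\end{enumerate}
\end{theorem}

By part~2 and \eqref{eq:even}, the triangle-free density tends to zero for all
$q\ge3$ and $r\ge2$, except possibly when $q=r=3$. Part~3 proves the conjecture
of~\cite{CMN} with the triangle replaced by a large fixed clique. Part~1 is
immediate from Theorem~\ref{thm:main}, since a code of distance greater than $r$
is an independent set in $H_q(n,r)$.

\begin{proof}[Proof of part 2]
Let $A\subseteq[q]^n$ satisfy $n|A|>3hq\cdot q^n$. A \emph{flag} is a pair
$(x,i)$ with $x\in A$ and $1\le i\le n$. Its \emph{root} is $x$, its
\emph{direction} is $i$, and its \emph{leaves} are the $q-1$ words that differ
from $x$ exactly in coordinate $i$. Start with all $n|A|$ flags and apply the
following rules for as long as possible.
\begin{itemize}
\item If a word is the root of between $1$ and $3h$ remaining flags, delete
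them.
\item If the remaining flags having a given word as a leaf use between $1$ and
$3h$ directions, delete them. There are at most $3h(q-1)$ such flags.
\end{itemize}
Each word triggers each rule at most once. So at most $3hq\cdot q^n$ flags are
deleted, and some survive. From now on, roots and leaves refer to surviving
flags. Whichever $3h$ directions we forbid, we can change one coordinate to
move from a root to a leaf, from a leaf to a root, or from a leaf to another
leaf. The last move uses $q\ge3$.

Take a surviving flag with direction $i$, and choose three distinct words among
its root and leaves. If $q\ge4$, choose three leaves. From each of the three
words take $h$ steps, the first $h-1$ to leaves and the last to a root. This is
also possible when starting from the root, since then $q=3$ and $h\ge2$. At
every step avoid $i$ and all directions used earlier in any of the walks. At
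most $3h$ directions are ever forbidden. The three endpoints lie in $A$ and are
at pairwise distance $2h+1$, so $A$ is not triangle-free.

The matching bound $T_q(n,3)\ge q^nn^{-1-o(1)}$ is proved in~\cite{CMN} and also
follows from~\cite{Yek}.
\end{proof}

\begin{proof}[Proof of part 3]
By \eqref{eq:even}, only the lower bound is needed. Let $n\ge\max\{q,h\}$ and
choose a prime $p$ with $n<p\le2n$. Color $x\in[q]^n$ by
$(\sum_i x_ii^j)_{j=1}^h\in\F_p^h$. A largest color class $A$ has size at least
$q^n/(2n)^h$.

We claim that every word $z$ is at distance exactly $h$ from at most
$L=(2q)^hh!$ words of $A$. Such a word is specified by distinct positions
$u_1,\dots,u_h$ and differences $c_1,\dots,c_h\in\{\pm1,\dots,\pm(q-1)\}$.
These satisfy
\[
 \sum_{l=1}^h c_lu_l^j=b_j\quad\text{in }\F_p\qquad(1\le j\le h),
\]
where the $b_j$ depend only on $z$ and the color. Fix the $c_l$. As
in~\cite{YD}, the Jacobian determinant is
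$h!\prod_lc_l\prod_{l<l'}(u_{l'}-u_l)\ne0$, so each of these solutions is
isolated. By B\'ezout's theorem there are at most $h!$ of them. This proves the
claim.

Put $s_0=(4h)!\,L^{4h}+2$, and suppose that $A$ contains a clique of size
$s_0$. Fix one member $y$. To each other member $x$ associate the set
\[
 \{i:x_i\ne y_i\}\ \cup\ \{(i,x_i):x_i\ne y_i\}.
\]
These sets are distinct and have $4h$ elements each. By the Erd\H os--Rado
sunflower lemma~\cite{ER}, some $L+1$ of them have all their pairwise
intersections equal to a common core. Let $S$ be the set of coordinates in the
core, and consider the corresponding $L+1$ words.

If $i\in S$, two of the words have the same symbol at $i$, since $L+1>q$. That
coordinate--symbol pair lies in the core, so all the words agree at $i$.
Outside $S$, the words differ from $y$ on disjoint sets of size $2h-|S|$. Their
pairwise distance is $2h$, so $2h-|S|=h$. All $L+1$ words are therefore at
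distance $h$ from the word that agrees with them on $S$ and with $y$ elsewhere.
This contradicts the claim.
\end{proof}

\section{What remains open}

We have not determined $c(4,d)$. For large $d$ it lies between about $d/2$ and
about $2d/3$, and by Theorem~\ref{thm:barrier} any further improvement must
leave the class of algebraic check systems. We do not know whether the BCH
constant $1-1/q$ can be lowered for any prime power $q>2$ other than $4$
and~$8$. The even-distance conjecture of~\cite{CMN} remains open for triangles,
as does the question whether $T_3(n,3)=o(3^n)$.

\end{document}
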